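\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\Dol}{\mathrm{Dol}}
\newcommand{\har}{\mathrm{har}}
\DeclareMathOperator{\Hom}{Hom}
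\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Sp}{Sp}

\title{Stable cohomology of universal character varieties of real Lie groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the universal $G$-character variety over $\M_g$, as a stack and without any smoothness hypothesis, for real simple Lie groups $G$ with finite fundamental group. If $G$ has no $\Theta$-positive structure, for instance if $G$ is complex, we show that its stable integral cohomology is that of the Madsen--Weiss space of $BG$. If $G$ has such a structure, there are further classes, carried by Higgs bundles that are Fuchsian away from finitely many points. We compute the stable rational cohomology for all adjoint $G$ outside two families of odd orthogonal groups, in one of which stability fails. In types $A$, $D$, $E$ and $G_2$ it consists of one copy of the Madsen--Weiss algebra of $BG$ for each connected component, although these copies are not distributed one to a component.
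\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The rational cohomology of $\M_g$ stabilizes in degrees at most $s(g):=\frac{2g-2}{3}$, and Madsen and Weiss identified the limit with the polynomial algebra on the $\kappa$-classes \cite{MW}. There are stability theorems for curves carrying local systems with a finite structure group \cite{EVW,Putman}. Banerjee, Jackson, Larsen, Payne, and Zhong took up groups of positive dimension \cite{BJLPZ}. They computed the stable rational cohomology of the smooth universal character varieties of $\PGL_n(\CC)$, $\SL_n(\CC)$ and $\GL_n(\CC)$, and an appendix by Larsen and Mauri treats the intersection cohomology of the singular ones. For $\PGL_n(\CC)$ the answer is the one that Cohen and Madsen found for surfaces with an arbitrary topological bundle \cite{CM}. Thus stable cohomology does not detect flatness.

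We ask for which Lie groups this remains true, and what replaces it when it fails. Throughout, $g\geq2$, and $G$ is a connected linear semisimple real Lie group with finite fundamental group. Complex and compact groups are allowed. Let
\[
\M_B^G(S_g):=[\Hom(\pi_1(S_g),G)/G],
\]
and let $\M_B^G(\C_g)\to\M_g$ be the universal character variety, the stack of curves with a flat $G$-bundle. Its fiber is $\M_B^G(S_g)$, whose cohomology is the equivariant cohomology of the representation variety. A subscript $d\in\pi_1(G)$ fixes the topological type of the bundle.

The answer is governed by the $\Theta$-positive structures of Guichard and Wienhard \cite{GW}. A simple group with finite fundamental group has one exactly when it is split, locally isomorphic to $\SO(p,q)$ with $3\leq p\leq q$, or a quaternionic form of $E_6$, $E_7$ or $E_8$.

\begin{theorem}\label{thm:integral}
Assume that no simple factor of $G$ has a $\Theta$-positive structure, and let $d\in\pi_1(G)$. Then $\M_B^G(S_g)_d\to\Map(S_g,BG)_d$ is an isomorphism on integral cohomology in degrees at most $g-2$, and
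\[
H^k\big(\M_B^G(\C_g)_d;\ZZ\big)\cong H^k\big(\Omega^\infty_0(MTSO(2)\wedge BG_+);\ZZ\big)\qquad\text{for }k\leq s(g).
\]
\end{theorem}

\noindent This applies to every complex semisimple group and every topological type. It also applies to $\SL_n(\mathbb H)$, $\SO_0(1,q)$ with $q\geq 3$, $\Sp(p,q)$, $F_{4(-20)}$ and $E_{6(-26)}$. For compact groups the first statement goes back to Atiyah and Bott \cite{AB}.

When $G$ has a $\Theta$-positive structure the conclusion is false, because of the Hitchin and Cayley components \cite{Hitchin92,BCGGO}. To describe what happens instead, we set, for a graded vector space $W$,
\[
A(W):=\Sym^\bullet\Big(\big((W\otimes\QQ[\psi])[2]\big)_{>0}\Big),\qquad A_G:=A\big(H^*(BG;\QQ)\big).
\]
Here $\psi$ has degree $2$, and $[i]$ lowers degrees by $i$. The algebra $A_G$ is the rational cohomology of the infinite loop space in Theorem~\ref{thm:integral}.

\begin{theorem}\label{thm:main}
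Let $G$ be simple and adjoint. Exclude the groups $\SO_0(p,q)$ with $3\leq p<q$ for which either $q=p+1$, or $p$ is even and $q$ is odd. Let $g\geq5$ and $k\leq s(g)$.
\begin{enumerate}
\item The dimension of $H^k(\M_B^G(\C_g);\QQ)$ is independent of $g$, and it is zero if $k$ is odd.
\item If $G$ has type $A$, $D$, $E$ or $G_2$, then $H^k(\M_B^G(\C_g);\QQ)$ is isomorphic to the degree $k$ part of $A_G^{\oplus N}$, where $N$ is the number of connected components of $\M_B^G(\C_g)$.
\end{enumerate}
\end{theorem}

\noindent Formula \eqref{eq:general} gives the stable limit in every case of (1). The formula in (2) does not hold one component at a time. A Hitchin component is contractible, so over $\M_g$ it contributes only the cohomology of $\M_g$. The rest of its copy of $A_G$ appears as non-tautological cohomology of the other components. Figure~\ref{fig:table} shows this for $\SL_3(\RR)$.

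\begin{figure}[ht]
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{|l|c|c|c|c|c|c|}
\hline
degree $k$: &0&2&4&6&8&10\\ \hline
$A_G$ &1&2&5&11&23&45\\
all three components &3&6&15&33&69&135\\
the Hitchin component &1&1&2&3&5&7\\
the other two components &2&5&13&30&64&128\\ \hline
\end{tabular}
\caption{Stable Betti numbers of $\M_B^G(\C_g)$ for $G=\SL_3(\RR)$.}
\label{fig:table}
\end{figure}

Theorem~\ref{thm:main} rests on the following decomposition, which also holds for a fixed curve. Let $K$ be the complexification of a maximal compact subgroup of $G$. In \S\ref{sec:morse} we define the \emph{special} rational cocharacters $\zeta$ of $K$, and stacks $\Q_{\zeta,w}$ of Higgs bundles graded by $\zeta$. For the groups in the next theorem, a special $\zeta$ is either $0$ or comes from a magical $\mathfrak{sl}_2$-triple in the sense of \cite{BCGGO}. For $\zeta=0$ there is just one stack, $\Q_{0,0}=\Bun_K$. For $\zeta\neq0$, the stack $\Q_{\zeta,w}$ parametrizes Higgs bundles that are modeled on the triple away from a divisor of degree $w$.

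\begin{theorem}\label{thm:decomp}
Let $G$ be simple and not locally isomorphic to any $\SO(p,p+1)$. For $k\leq g-3$,
\[
H^k\big(\M_B^G(\C_g);\QQ\big)\cong\bigoplus_{\zeta}\ \bigoplus_{w\geq0}H^{k-2w}(\Q_{\zeta,w};\QQ),
\]
where $\zeta$ runs over the $K$-conjugacy classes of special cocharacters. The same holds for $\M_B^G(S_g)$, with the stacks $\Q_{\zeta,w}$ taken over a fixed curve.
\end{theorem}

\noindent For $k=0$ and $g\geq3$, this is the count of connected components conjectured for these groups in \cite{BCGGO}. That count was known for the classical groups; see \cite{ABCGGO} and the references in \cite{BCGGO}.

\begin{remark}
Two of our exclusions are forced, because the number of components of $\M_B^G(\C_g)$ is then unbounded in $g$. A simple group with infinite fundamental group is Hermitian, and the Toledo invariant takes more and more values. For $\SO_0(p,p+1)$, Collier found components of $p(2g-2)$ different homotopy types \cite{Collier}. One family is left open, namely $\SO_0(p,q)$ with $p\geq4$ even and $q>p+1$ odd. Theorem~\ref{thm:decomp} applies to it, but the stacks $\Q_{\zeta,w}$ involve branched double covers, and we do not prove that their cohomology stabilizes.
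\end{remark}

Our method is Hitchin's Morse theory for the scaling action on Higgs bundles \cite{Hitchin87,Hitchin92}. Bradlow, Garc\'ia-Prada and Gothen used bounds on the Morse index to compute homotopy groups of smooth moduli spaces \cite{BGG03,BGG08}, and singular cases of small rank are treated in \cite{DWW,WW}. We handle singularities in all ranks by applying Braden's hyperbolic localization to a Kirwan--Ness stratification of the stack. (Maulik and Shen apply it to coarse Higgs moduli spaces in \cite{MS}.) The comparison with surfaces in $BG$ is taken from \cite[\S5]{BJLPZ}, where it is credited to Randal-Williams.

\section{Universal character varieties}\label{sec:Betti}

Let $Y$ be a simply connected space of finite type. Write $\Sc_{g,n}(Y)$ for the moduli space of genus $g$ surfaces with $n\geq0$ parametrized boundary circles and a map to $Y$ that sends the boundary to the base point.

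\begin{theorem}[\cite{CM,GMTW,RW}]\label{thm:scanning}
The components of $\Sc_{g,n}(Y)$ are indexed by $\pi_2(Y)$. In degrees at most $s(g)$, each has the integral cohomology of $\Omega_0^\infty(MTSO(2)\wedge Y_+)$. Rationally this is $A(H^*(Y;\QQ))$, generated by the fiber integrals of the classes $\psi^ic$ with $c\in H^*(Y;\QQ)$.
\end{theorem}

Let $K_c\subset G$ be a maximal compact subgroup, with complexification $K$. Since $\pi_1(G)$ is finite, $K$ is semisimple. Let $\fg=\fk\oplus\fp$ be the complexified Cartan decomposition and $\theta$ its involution. A \emph{$G$-Higgs bundle} on a curve $X$ is a principal $K$-bundle $E$ together with $\varphi\in H^0(X,E(\fp)\otimes\omega)$, where $\omega$ is the canonical bundle. It is \emph{semistable} if the Higgs vector bundle $(E(\fg),\ad\varphi)$ is semistable.

Until the end of \S\ref{sec:small}, we may either fix $X$ or let it vary over $\M_g$. In either setting, $\M_B$, $\M_\Dol$ and $\Bun_K$ denote the stacks of flat $G$-bundles, semistable $G$-Higgs bundles and $K$-bundles. By \cite{AB}, $\Bun_K$ has the homotopy type of $\Map(S_g,BG)$ in the first setting, and of $\Sc_{g,0}(BG)$ in the second.

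The next statement is proved for $\SL_2(\CC)$ in \cite{DWW}, by a different argument.

\begin{prop}\label{prop:comparison}
For any constant coefficients, $H^*(\M_B)\cong H^*(\M_\Dol)$, compatibly with the maps to the moduli space of topological $G$-bundles.
\end{prop}

\begin{proof}
Let $\M_\har$ be the stack of solutions of Hitchin's equations, modulo $K_c$-valued gauge transformations. It maps to $\M_B$ and to $\M_\Dol$, and we show that both maps are isomorphisms on cohomology. This can be checked locally on $\M_g$, so we may frame all bundles along a section. The three stacks then become $[R_\har/K_c]$, $[R_B/G]$ and $[R_\Dol/K]$.

For complex groups, Simpson shows that $R_\har$ embeds as a closed subspace of both $R_B$ and $R_\Dol$, and that it is proper over the coarse moduli spaces \cite[\S7 and \S9]{Simpson}. The three spaces for $G$ are open and closed in the fixed loci of compatible involutions on the three spaces for $G_\CC$. Hence the same holds for $G$. By \cite{Corlette,GGM}, $R_\har$ consists of one $K_c$-orbit in each closed orbit. Moreover, the stabilizer in $K_c$ of a point of $R_\har$ is a maximal compact subgroup of its stabilizer in $G$ or in $K$.

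Let $R$ be $R_B$ or $R_\Dol$, and let $M$ be its space of closed orbits. Locally on $M$, there is a $K_c$-equivariant deformation retraction of $R$ over $M$ onto a Kempf--Ness set. This set is proper over $M$, and its fibers are single $K_c$-orbits \cite{Schwarz,RS}. By proper base change, the direct image of the constant sheaf along $[R/K_c]\to M$ has as its stalks the $K_c$-equivariant cohomology groups of the closed orbits. These are the cohomology groups of the classifying spaces of the stabilizers. The same holds for $[R_\har/K_c]\to M$, and restriction is an isomorphism on stalks. Now apply the Leray spectral sequence.
\end{proof}

\section{Morse theory on the stack of Higgs bundles}\label{sec:morse}

\subsection{Hodge bundles and their index}

Let $\zeta\in\fk$ be a rational cocharacter of $K$. Write $K_0$ for its centralizer, and $\fk_k$ and $\fp_k$, with $k\in\QQ$, for its eigenspaces. A \emph{Hodge bundle of type $\zeta$} is a $K_0$-bundle $E$ together with $\varphi\in H^0(X,E(\fp_1)\otimes\omega)$. Its deformation complex as a $G$-Higgs bundle is the direct sum of the complexes
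\[
D_k\colon\ E(\fk_k)\xrightarrow{\ \ad\varphi\ }E(\fp_{k+1})\otimes\omega,
\]
placed in degrees $0$ and $1$. Its \emph{index} is $-\chi(D_{>0})$. The following is a form of the index estimate in \cite{BGG03}.

\begin{lemma}\label{lem:index}
Let $(\mathcal E,\Phi)$ be a semistable Higgs vector bundle of slope $\mu$. Suppose that $\mathcal E=A\oplus A'=B\oplus B'$, with $\Phi(A)\subset B\otimes\omega$ and $\Phi(A')\subset B'\otimes\omega$. If the kernel and cokernel of $\Phi\colon A\to B\otimes\omega$ have ranks $a$ and $b$, then
\[
-\chi(A\to B\otimes\omega)\geq(g-1-\mu)a+(g-1+\mu)b.
\]
\end{lemma}

\begin{proof}
The left side is $\chi(\mathrm{coker})-\chi(\ker)$. The kernel is a Higgs subsheaf of $\mathcal E$, so its degree is at most $\mu a$. The sheaf $\mathrm{coker}\otimes\omega^{-1}$ is a Higgs quotient of $\mathcal E$, so its degree is at least $\mu b$. Apply Riemann--Roch.
\end{proof}

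\begin{definition}
We call $\zeta$ \emph{special} if $\ad e\colon\fk_{>0}\to\fp_{>1}$ is bijective for some $e\in\fp_1$. In this case, let $\Delta(e)$ be the determinant of this map. Let $\Q_{\zeta,w}$ be the stack of Hodge bundles of type $\zeta$, semistable or not, for which $\Delta(\varphi)$ is nonzero and vanishes on a divisor of degree $w$.
\end{definition}

The polynomial $\Delta$ is a relative invariant of $K_0$. Its character, written additively, is $\delta:=\det\fp_{>1}-\det\fk_{>0}$. On $\Q_{\zeta,w}$ the complex $D_{>0}$ is quasi-isomorphic to a torsion sheaf of length $w$, placed in degree $1$. So the index is $w$, and $\mathbb H^2(D_{>0})=0$. Lemma~\ref{lem:index} with $\mu=0$ gives the following.

\begin{corollary}\label{cor:small}
A semistable Hodge bundle of type $\zeta$ has index $w\geq0$. If $w<g-1$, then $\zeta$ is special and the bundle lies in $\Q_{\zeta,w}$.
\end{corollary}

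\subsection{The stratification}

The group $\CC^*$ acts on $\M_\Dol$ by scaling $\varphi$. By Simpson's construction \cite{Simpson}, $\M_\Dol$ has a quasi-projective good moduli space $M$ with a $\CC^*$-linearized ample line bundle $\mathcal L$. Since the Hitchin map is proper, every $\CC^*$-orbit in $M$ has a limit as $t\to0$.

Fix a faithful representation $V_0$ of $K$. For $l\gg0$, the spaces $H^0(X,(\OO\oplus E(V_0))\otimes\omega^l)$ form a vector bundle on $\M_\Dol$ on which all stabilizers act faithfully. Its frame bundle $Y$ is therefore a scheme, affine over $M$. We have $\M_\Dol=[Y/\Gamma]$ for a general linear group $\Gamma$, and $\Gamma\times\CC^*$ acts on $Y$.

Let $\lambda$ be a rational cocharacter of $\Gamma\times\CC^*$ whose second component is $1$. Let $P\subset\Gamma$ be the associated parabolic subgroup and $L$ its Levi subgroup. If $\lambda$ fixes a point of $Y$, then it acts on the corresponding bundle $E$ by automorphisms that rescale $\varphi$. This gives the point the structure of a Hodge bundle. In this way $[Y^\lambda/L]$ is open in the disjoint union, over all types $\zeta$, of the stacks of Hodge bundles. The cocharacter $\lambda$ acts on $\mathbb H^*(D_k)$ with weight $-k$. For an open subset $Z\subset Y^\lambda$, let $Z^+$ and $Z^-$ be the schemes of points whose limit under $\lambda(t)$, as $t\to0$ and as $t\to\infty$ respectively, lies in $Z$.

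\begin{prop}\label{prop:strata}
The scheme $Y$ is a finite disjoint union of locally closed invariant strata, which can be ordered so that every initial union is open. Each stratum has the form $S=\Gamma\times_PZ^+$, for some $\lambda$ as above and some $L$-invariant open subset $Z\subset Y^\lambda$. The stabilizer in $\Gamma\times\CC^*$ of a point of $Z^+$ is contained in $P\times\CC^*$.
\end{prop}

\begin{proof}
Cover $M$ by affine sets $M_{s_i}$, where the $s_i$ are sections of a power of $\mathcal L$. A large enough invariant space of sections of a further power embeds $Y$ equivariantly in some $\PP(V)$, with each $Y_{s_i}$ closed in its affine chart. Then $Y$ is a saturated open subset of the $\Gamma$-semistable locus of its closure $\overline Y$.

Twist $V$ by a character of $\CC^*$ so that all its weights $(\xi,r)$ for $\Gamma\times\CC^*$ satisfy $0<r\leq r_0$. Give the space of weights the Weyl-invariant squared norm $R|\xi|^2+r^2$, with $R\gg0$. Consider the Kirwan--Ness stratification of $\overline Y$ for the group $\Gamma\times\CC^*$ \cite{Kempf}, \cite[\S\S12--13]{Kirwan}. Its strata have all the stated properties, and they are ordered by the function
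\[
d(y)=\max_{\gamma\in\Gamma}\ \mathrm{dist}\big(0,\text{ convex hull of the weights of }\gamma y\big).
\]
Since $r>0$ on every such polytope, the cocharacter of each stratum has positive second component, which we normalize to be $1$.

It remains to see that intersecting with $Y$ preserves the form of the strata. A point $y$ is $\Gamma$-semistable exactly when all its polytopes meet the axis $\xi=0$, and then $d(y)\leq r_0$. Only finitely many polytopes occur, so for large $R$ all other points have $d(y)>r_0$. Thus the $\Gamma$-semistable locus is a union of strata. Suppose that $y\in Y$ flows to $z$ within its stratum. Then $z$ is $\Gamma$-semistable, and its image in the GIT quotient is the limit of the $\CC^*$-orbit of the image of $y$. This limit lies in $M$, so $z\in Y$. Conversely, $z\in Y$ implies $y\in Y$, because $Y$ is open in $\overline Y$.
\end{proof}

We call $[Z/L]$ the \emph{center} of the stratum. After subdividing the strata, we may assume that the type and the index are constant on each center. Following Kempf, we say that $\lambda$ is \emph{optimal} for the points of $Z^+$. Every maximal torus of $P\times\CC^*$ contains a cocharacter that is optimal for a given point of $Z^+$.

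\subsection{Local cohomology of the strata}

The scheme $Y$ is singular, so the strata need not have normal bundles. The next statement takes the place of the Thom isomorphism.

\begin{prop}\label{prop:local}
Let $S$ be a stratum of index $w$, closed in an invariant open subset $U\subset Y$. The following hold for both $\Gamma$- and $(\Gamma\times\CC^*)$-equivariant cohomology.
\begin{enumerate}
\item The local cohomology $H^i_S(U;\ZZ)$ vanishes for $i<w$.
\item If $w<g-1$, then $H^i_S(U)$ is the cohomology of the center in degree $i-2w$.
\end{enumerate}
In case \textup{(2)}, the map $H^*_S(U;\QQ)\to H^*(U;\QQ)$ is injective in $(\Gamma\times\CC^*)$-equivariant cohomology.
\end{prop}

\begin{proof}
We write the proof for $\Gamma$; the factor $\CC^*$ can be carried along throughout. Put $m=\dim\Gamma/P$. Since $Z^+$ is a fiber of the homogeneous bundle $S\to\Gamma/P$, cup product with the Thom class of a point of $\Gamma/P$ gives
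\[
H^i_{\Gamma,S}(U)\cong H^{i+2m}_{L,Z^+}(U).
\]
By Braden's theorem \cite{Braden,DG}, restriction to $Z^-$ is an isomorphism
\[
H^*_{L,Z^+}(U)\cong H^*_{L,Z}(Z^-)\cong H^*_L(Z;Rq_!\ZZ),
\]
where $q\colon Z^-\to Z$ is the limit map. Since $\lambda$ contracts $q^{-1}(z)$ to $z$, the stalk of $Rq_!\ZZ$ at $z$ is the local cohomology of $q^{-1}(z)$ at $z$.

Put $h^j=\dim\mathbb H^j(D_{>0})$ at $z$. The Lie algebra of the stabilizer of $z$ is $\bigoplus_k\mathbb H^0(D_k)$, and it lies in the Lie algebra of $P$. So $h^0=0$, the index is $w=h^1-h^2$, and the negative weight part of $T_zY$ has dimension $m+h^1$. By deformation theory, the completion of $Y$ at $z$ is the zero locus of a $\lambda$-equivariant map $T_zY\to\bigoplus_k\mathbb H^2(D_k)$. Only the equations of negative weight survive on $q^{-1}(z)$. Hence its germ at $z$ is cut out by $h^2$ equations in $\CC^{m+h^1}$.

The unipotent radical opposite to $P$ acts on $q^{-1}(z)$, with trivial stabilizer at $z$. So this germ is the product of $\CC^m$ with a germ cut out by $h^2$ equations in $\CC^{h^1}$. The link of the latter is $(h^1-h^2-2)$-connected, by Hamm's theorem \cite{Hamm}. Therefore $Rq_!\ZZ$ vanishes in degrees below $2m+w$, which proves (1).

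If $w<g-1$, then $h^2=0$ by Corollary~\ref{cor:small}. There are then no equations of negative weight, so $q$ is smooth of relative dimension $m+w$. The Thom isomorphism for $Z\subset Z^-$ gives (2).

Under this isomorphism, restricting a class to $Z$ and multiplying by the Euler class of the tangent space of $\Gamma/P$ becomes multiplication by the Euler class of $Z$ in $Z^-$. Now $\lambda$ fixes $Z$ and acts on this normal bundle with nonzero weights. By \cite[Proposition~13.4]{AB}, its Euler class is not a zero divisor in $H^*_{L\times\CC^*}(Z;\QQ)$. This proves the injectivity.
\end{proof}

\section{Hodge bundles of small index}\label{sec:small}

\subsection{Special cocharacters}

Let $(e,x,f)$ be an $\mathfrak{sl}_2$-triple with $e,f\in\fp$ and $x\in\fk$, and let $\fc$ be its centralizer. The triple is \emph{magical} if $\fc\subset\fk$ and every highest weight vector of positive weight lies in $\fp$. Magical triples exist exactly when $G$ has a $\Theta$-positive structure \cite[Theorems~C and~D]{BCGGO}. They are even. Hence $\zeta=x/2$ is special, and $e$ lies in the open $K_0$-orbit in $\fp_1$, with stabilizer algebra $\fc$. We now prove a converse, by an argument that is uniform in the type of $G$.

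\begin{prop}\label{prop:special}
Let $G$ be simple and let $\zeta\neq0$ be special. Then $\zeta=x/2+s$, for a magical triple $(e,x,f)$ and an element $s$ of the center of $\fc$.
\end{prop}

\begin{proof}
If $G$ is complex, then $\dim\fk_k=\dim\fp_{k+1}=\dim\fk_{k+1}$ for all $k>0$, which forces $\zeta=0$. So we may assume that $\fg$ is simple.

By Vinberg \cite{Vinberg}, $K_0$ has an open orbit in $\fp_1$. Choose $e$ in this orbit with $\Delta(e)\neq0$. Then $\ad e\colon\fk_k\to\fp_{k+1}$ is injective for $k>0$ and surjective for $k\geq0$. We have $e\neq0$, since otherwise $\zeta$ would be central in the semisimple algebra $\fk$. Complete $e$ to a triple with $x\in\fk_0$ and $f\in\fp_{-1}$, and put $s=\zeta-x/2\in\fc$.

\smallskip\noindent\emph{Step 1: strings.} Decompose $\fg$ into \emph{strings}, meaning $\theta$-stable irreducible $\mathfrak{sl}_2$-submodules on which $s$ acts by a scalar $\sigma$. A string of highest weight $n$ has $\zeta$-weights running from $\sigma-n/2$ at the bottom to $\sigma+n/2$ at the top. Its weight spaces lie alternately in $\fk$ and $\fp$.

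By injectivity, a top in $\fk$ has $\zeta$-weight at most $0$. By surjectivity, a bottom in $\fp$ has $\zeta$-weight less than $1$. Dually, under the Killing form, a bottom in $\fk$ has $\zeta$-weight at least $0$, and a top in $\fp$ has $\zeta$-weight greater than $-1$. This leaves four kinds of string:
\begin{itemize}
\item[(a)] both ends in $\fk$, with $n=0$ and $\sigma=0$;
\item[(b)] both ends in $\fp$, with $n$ even and $|\sigma|<n/2+1$;
\item[(c)] top in $\fp$ and bottom in $\fk$, with $n$ odd and $\sigma\geq n/2$;
\item[(d)] top in $\fk$ and bottom in $\fp$, with $n$ odd and $\sigma\leq-n/2$.
\end{itemize}
The bracket of two strings $(n,\sigma)$ and $(n',\sigma')$ is a sum of strings $(n+n'-2j,\sigma+\sigma')$ with $0\leq j\leq\min(n,n')$. By the Clebsch--Gordan formula, the sign of $\theta$ on the top of such a summand is $(-1)^j$ times the product of its signs on the two original tops.

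Bracketing with a trivial string of kind (b) preserves $n$, reverses the sign of the top, and changes $\sigma$ by less than $1$. By the list, it therefore kills every nontrivial string. The nontrivial strings generate a nonzero ideal, hence all of $\fg$. So there are no trivial strings of kind (b). It follows that $\fc$ is the sum of the strings of kind (a), and that $s$ is central in $\fc$. If there are no strings with $n$ odd, the triple is magical and we are done. We assume that there are some, and derive a contradiction.

\smallskip\noindent\emph{Step 2: a short grading.} Let $\fg^+$, $\fg^-$ and $\fg^0$ be the sums of the strings of kind (c), of kind (d), and with $n$ even.

Suppose that the bracket of $(n,\sigma)$ of kind (b) with $(n',\sigma')$ of kind (c) has a summand of kind (d). Then $j$ is even, and
\[
-\tfrac n2-1+\tfrac{n'}2<\sigma+\sigma'\leq-\tfrac{n+n'}2+j.
\]
This forces $j=n'$, which is odd. So there is no such summand, and $[\fg^0,\fg^+]\subset\fg^+$.

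A summand of the bracket of two strings of kind (c) has $\sigma+\sigma'\geq(n+n')/2>0$. It must be of kind (b), so $j$ is odd. This violates $\sigma+\sigma'<(n+n')/2-j+1$. Hence $[\fg^+,\fg^+]=0$.

The same arguments apply to $\fg^-$. Thus $\fg=\fg^-\oplus\fg^0\oplus\fg^+$ is a grading with degrees $-1,0,1$, defined by a central element $y$ of $\fg^0$.

\smallskip\noindent\emph{Step 3: the odd strings have $n=1$.} Let $n$ be the largest weight of $x$ on $\fg^+$, and suppose $n\geq3$. Let $w_0$ be the Weyl element of the triple. Choose a $w_0$-stable Cartan subalgebra of the centralizer of $x$; it contains $x$ and $y$. Order the roots first by $y$ and then by $x$. Let $\beta$ be the highest root, and put $\gamma=w_0\beta$. Both are long roots of $\fg^+$, with $\beta(x)=n$ and $\gamma(x)=-n$.

Choose root vectors $v$ and $v'$ for $\beta$ and $-\beta$ with $[v,v']=\beta^\vee$. Then $v$ is a top of kind (c) and $v'$ is a bottom of kind (d). Both lie in $\fp$, so $\beta^\vee\in\fk$. On the zero weight space of $x$ in $\fk$, the element $w_0$ acts by $+1$ on strings of kind (a) and by $-1$ on strings of kind (b). Hence $\beta^\vee+\gamma^\vee\in\fc$. This element therefore acts on all the vectors $(\ad f)^iv$ by the same scalar $2+\beta(\gamma^\vee)$, which is at least $2$ because $\beta+\gamma$ is not a root.

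The vector $(\ad f)^{n-1}v$ is a nonzero sum of root vectors for roots $\alpha\neq\beta,\gamma$. For these, $\alpha(\beta^\vee)\leq1$ and $\alpha(\gamma^\vee)\leq1$. We conclude that $\beta(\gamma^\vee)=0$ and $\alpha(\beta^\vee)=1$. Since $[f,v']=0$, it follows that
\[
(\ad f)^{n-1}\beta^\vee=[(\ad f)^{n-1}v,v']\neq0,\qquad(\ad f)^{n}\beta^\vee\in[\fg_\gamma,\fg_{-\beta}]=0.
\]
As $n-1$ is even, $(\ad f)^{n-1}\beta^\vee$ is a lowest weight vector in $\fk$ of negative even weight. This contradicts the list, so $n=1$.

\smallskip\noindent\emph{Step 4: conclusion.} The element $\zeta_0=(x+y)/2$ now acts by $0$ on $\fg^\pm\cap\fk$ and by $\pm1$ on $\fg^\pm\cap\fp$. Since $\fg$ is simple, $\fg^0=[\fg^+,\fg^-]$. Hence $\zeta_0$ has eigenvalues $0,\pm1$ on all of $\fg$, and $\theta=\exp(\pi i\ad\zeta_0)$. So $\zeta_0$ is a nonzero central element of $\fk$, which is impossible.
\end{proof}

\subsection{The determinant}\label{subsec:delta}

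Let $G$ be simple and not locally isomorphic to $\SO(p,p+1)$. We go through the magical triples, as classified in \cite[Theorem~C and \S4]{BCGGO}. In each case $\fc$ is semisimple or zero, so the nonzero special cocharacters are exactly the elements $\zeta=x/2$.

Moreover, in each case $\fp_1$ is a direct sum of simple Jordan algebras $J$, on which $K_0$ acts through the identity components of their structure groups. Each $J$ has a rank $r\leq3$ and a Peirce multiplicity $a$; a line has $r=1$ and $a=0$. The open orbit is the locus where all the norms $N_J$ are nonzero. Thus $\Delta=\prod_JN_J^{w_J}$, and the exponents can be read from the character $\delta$.

\smallskip\noindent(i) \emph{Principal triples in split groups.} Here $\fc=0$, and $\fp_1$ is a sum of lines indexed by the $\theta$-orbits of simple roots. Types $B$ and $C$ are excluded, and type $D$ falls under (ii).

For $G_2$, $F_4$, $E_7$ and $E_8$ we have $\delta=\sum(-1)^{\mathrm{ht}\,\alpha-1}\alpha$, summed over the roots of height at least $2$. For $E_6$, write $\fg=\mathfrak f_4\oplus\CC^{26}$; in degree $k$, the involution $\theta$ acts by $(-1)^k$ on the first summand and by $(-1)^{k+1}$ on the second. For $\mathfrak{sl}_n$, use $\fk=\bigwedge^2\CC^n$ and $\fp=\Sym^2_0\CC^n$. Adding up weights gives the following values.
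\[
\begin{array}{l|l|l}
\fg&\fk&w_J\\ \hline
\mathfrak{sl}_{2m+1}&\mathfrak{so}_{2m+1}&1,3,\dots,2m-1\\
\mathfrak{sl}_{2m}&\mathfrak{so}_{2m}&1,3,\dots,2m-3,m-1\\
G_2&\mathfrak{sl}_2\oplus\mathfrak{sl}_2&1,1\\
F_4&\mathfrak{sp}_6\oplus\mathfrak{sl}_2&1,3,5,1\\
E_6&\mathfrak{sp}_8&1,5,7,3\\
E_7&\mathfrak{sl}_8&1,4,5,7,6,3,2\\
E_8&\mathfrak{so}_{16}&3,7,9,13,11,7,5,1
\end{array}
\]
The exceptional rows follow Bourbaki's numbering, with that of $F_4$ used for $E_6$. In every row, the $w_J$ are the exponents of $\fk$.

\smallskip\noindent(ii) \emph{The groups $\SO(p,q)$ with $3\leq p\leq q$.} Put $n=q-p+1$, so $n\neq2$. The triple is principal in $\mathfrak{so}_{2p-1}$, and $\fc=\mathfrak{so}_n$. For $1\leq j\leq p-1$, the standard representation has one line of $\zeta$-weight $j$; call its character $u_j$, and put $u_0=0$.

We have $\fp_1=J_1\oplus\dots\oplus J_{p-1}$, where $J_j$ is a line with character $u_j-u_{j-1}$. There is one exception. For $p$ even, $J_1$ is a quadratic space of dimension $n+1$ whose norm has character $2u_1$. It has $r=2$ and $a=n-1$, and it splits into two lines if $n=1$.

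Summing over the second exterior power of the standard representation gives
\[
\delta=\sum_{j=1}^{p-1}\big(1+(-1)^{p-1-j}n\big)u_j-u_{p-1}-\epsilon nu_1,
\]
where $\epsilon=1$ for $p$ even and $\epsilon=0$ for $p$ odd. Hence $w_{J_j}=p-j-1+n$ if $p-j$ is odd, and $w_{J_j}=p-j-1$ if $p-j$ is even. The exception is that $w_{J_1}=(p-2)/2$ for $p$ even.

\smallskip\noindent(iii) \emph{The quaternionic forms of $F_4$, $E_6$, $E_7$ and $E_8$.} Let $J$ have rank $3$ and multiplicity $a=1,2,4,8$ respectively. Then $\fc$ is $\mathfrak{so}_3$, $\mathfrak{sl}_3$, $\mathfrak{sp}_6$ or $\mathfrak f_4$. The positive part of $\fg$ consists of
\[
\fp_1=\CC\oplus J,\qquad\fk_2\cong J,\qquad\fp_3\cong J^*,\qquad\fk_4\cong\CC,\qquad\fp_5\cong\CC.
\]
The map $\fk_4\to\fp_5$ is multiplication by the coordinate on the line, so the line has exponent $1$. The determinant of $\fk_2\to\fp_3$ is a relative invariant of $J$ of degree $3a+3$, so $w_J=a+1$.

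\smallskip
All these exponents are positive. This proves the following lemma, which is trivially true for $\zeta=0$ and any $G$, with $\fc=\fk$.

\begin{lemma}\label{lem:open}
Let $\zeta$ be special. The locus $\Delta\neq0$ is the open $K_0$-orbit in $\fp_1$, and its stabilizer algebra $\fc$ is semisimple or zero.
\end{lemma}

\subsection{The centers of small index}

In this subsection $G$ is as in Theorem~\ref{thm:integral} or Theorem~\ref{thm:decomp}. A cocharacter is special exactly when its components in the simple factors are special. So in the first case, Proposition~\ref{prop:special} leaves only $\zeta=0$.

\begin{prop}\label{prop:center}
Let $\zeta$ be special and let $w<g-1$. Then $\Q_{\zeta,w}$ is smooth. The centers of type $\zeta$ and index $w$ form an open substack of it, whose complement has codimension at least $g-1$.
\end{prop}

\begin{proof}
Deformations of a Hodge bundle are governed by $D_0$. By Lemma~\ref{lem:open}, its differential is generically surjective on $\Q_{\zeta,w}$, so $\mathbb H^2(D_0)=0$. Thus $\Q_{\zeta,w}$ is smooth, of dimension $-\chi(D_0)$ relative to the moduli of the curve. It contains the centers by Corollary~\ref{cor:small}.

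Let $z=(E,\varphi)\in\Q_{\zeta,w}$ lie outside the centers. We claim that $E$ has a reduction to the parabolic subgroup of a nonzero rational cocharacter $\nu$ of $K_0$, with two properties. First, $\varphi$ has $\nu$-weights $\geq0$. Second, for some $\varepsilon\in\{0,1\}$, the weight $j$ piece of the associated graded of $(E(\fg),\ad\varphi)$ is semistable of slope $\varepsilon j$.

If $z$ is unstable, take the Harder--Narasimhan reduction of the associated $G_\CC$-Higgs bundle \cite{DP}, with $\varepsilon=1$. By uniqueness it is invariant under $\theta$ and $\zeta$, so it comes from a reduction of $E$.

If $z$ is semistable, lift it to $Y$, where it is fixed by a cocharacter $\lambda$ inducing its grading. The optimal parabolic subgroup for $z$ contains $\lambda$, so there is an optimal $\lambda'$ that commutes with $\lambda$. We have $\lambda'\neq\lambda$, since $z$ is not in a center. Under $\lambda'-\lambda$, which is a cocharacter of $\Gamma$, the point $z$ has a limit in $Y^\lambda$. This degeneration gives the required reduction, with $\varepsilon=0$.

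Now let $e\in\fp_1$ be the value of $\varphi$ at a general point, and put $e_0=\lim_{t\to0}\nu(t)e$. The function $\Delta(\nu(t)e)=t^{\langle\delta,\nu\rangle}\Delta(e)$ is regular at $t=0$ and $\Delta(e)\neq0$. Hence $\langle\delta,\nu\rangle\geq0$.

Let $D_{k,j}$ be the graded pieces of $D_k$, with kernel of rank $a_{k,j}$ and cokernel of rank $b_{k,j}$. Then $\sum_{k>0,\,j}j(b_{k,j}-a_{k,j})=\langle\delta,\nu\rangle$. By Lemma~\ref{lem:index},
\[
g-1>w=-\sum_{k>0,\,j}\chi(D_{k,j})\geq(g-1)\sum_{k>0,\,j}(a_{k,j}+b_{k,j})+\varepsilon\langle\delta,\nu\rangle.
\]
So all these ranks vanish. This means that $\Delta(e_0)\neq0$, and therefore $e_0$ lies in the open orbit.

In particular, every $D_{0,j}$ is generically surjective. So the stack of Hodge bundles with a reduction of type $\nu$ is smooth at our point, of relative dimension $-\sum_{j\geq0}\chi(D_{0,j})$. By Lemma~\ref{lem:index} again, its image in $\Q_{\zeta,w}$ has codimension at least
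\[
-\sum_{j<0}\chi(D_{0,j})\geq\sum_{j<0}(g-1-\varepsilon j)\,a_{0,j}.
\]
The stabilizer algebra of $e_0$ is semisimple and contains $\nu\neq0$. It therefore has a negative $\nu$-weight, so $a_{0,j}>0$ for some $j<0$. Thus the complement of the centers is covered by countably many constructible sets of codimension at least $g-1$.
\end{proof}

It follows that the union of these centers has the cohomology of $\Q_{\zeta,w}$ in degrees at most $2g-4$.

\begin{proof}[Proof of Theorem~\ref{thm:integral}]
Let $\mathcal Z\subset\Bun_K$ be the union of the centers of type $0$. The union $\mathcal U$ of the corresponding strata is the preimage of $\mathcal Z$ in $\M_\Dol$. It is open, and scaling $\varphi$ retracts it onto $\mathcal Z$. By Proposition~\ref{prop:center}, the composite
\[
H^k(\Bun_K;\ZZ)\to H^k(\M_\Dol;\ZZ)\to H^k(\mathcal U;\ZZ)
\]
is an isomorphism for $k\leq2g-4$.

All other strata have index at least $g-1$, by Corollary~\ref{cor:small}. So the second map is injective for $k\leq g-2$, by Proposition~\ref{prop:local}(1). Hence the first map is an isomorphism for $k\leq g-2$, both for a fixed curve and over $\M_g$. Since $\lfloor s(g)\rfloor\leq g-2$, the theorem follows from Proposition~\ref{prop:comparison} and Theorem~\ref{thm:scanning}.
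\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:decomp}]
Use rational coefficients, and add the strata one at a time, writing $U'=U\smallsetminus S$. We show by induction that, in degrees at most $g-3$, the restriction $H^*_{\Gamma\times\CC^*}(U)\to H^*_\Gamma(U)$ is surjective and
\[
H^*_\Gamma(U)\cong H^*_\Gamma(U')\oplus H^*_{\Gamma,S}(U).
\]

If $S$ has index at least $g-1$, then adding it changes neither theory in these degrees, by Proposition~\ref{prop:local}(1).

Otherwise, the connecting maps in $(\Gamma\times\CC^*)$-equivariant cohomology vanish, by the last part of Proposition~\ref{prop:local}. By induction, every $\Gamma$-equivariant class on $U'$ in our range lifts to a $(\Gamma\times\CC^*)$-equivariant class. So the $\Gamma$-equivariant connecting maps vanish too. Restriction is surjective on the center, because $L\times\CC^*$ is isogenous to the product of $L$ with the image of $\lambda$, which acts trivially on $Z$. Hence restriction is surjective on $U$.

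The theorem now follows from Propositions~\ref{prop:local}(2), \ref{prop:center} and \ref{prop:comparison}.
\end{proof}

\section{Computations of the stable rational cohomology}\label{sec:computations}

From now on, $G$ is as in Theorem~\ref{thm:main} and the curve varies over $\M_g$. We use complex coefficients. Fix a special $\zeta$, and let $C$ be the stabilizer in $K_0$ of a point $e$ of the open orbit in $\fp_1$. For $\zeta=0$ we have $C=K$. Otherwise, $C$ is the centralizer in $K$ of the magical triple.

\begin{lemma}\label{lem:connected}
The group $C$ is connected.
\end{lemma}

\begin{proof}
In case (i) of \S\ref{subsec:delta}, $C$ is trivial. In case (iii), the triple has Bala--Carter type $B_3$ or $D_4$, and its centralizer in the complex adjoint group is connected \cite[\S8.4]{CMc}.

In case (ii), its centralizer in $\SO_{p+q}$ is $\mathrm O_n$, where $A\in\mathrm O_n$ acts on the complementary $\CC^{2p-1}$ by $\det A$. This element lies in $\SO_p\times\SO_q$ exactly when $(\det A)^p=1$. So $C=\SO_n$ if $p$ is odd. If $p$ and $q$ are both even, then $n$ is odd and $C=\mathrm O_n/\{\pm1\}\cong\SO_n$. The remaining case is excluded by hypothesis.
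\end{proof}

\subsection{Local types}

Since $G$ is adjoint, $\zeta$ is an integral cocharacter. It is central in $K_0$ and acts on $\fp_1$ with weight one. After twisting $E$ by the bundle induced from $\omega$ through $\zeta$, we may therefore regard $\varphi$ as a section of $E(\fp_1)$.

Put $\OO=\CC[[t]]$ and $F=\CC((t))$. The germ of $\varphi$ at a point determines a $K_0(\OO)$-orbit in $\fp_1(\OO)\cap(K_0/C)(F)$, which we call its \emph{local type}. These orbits are classified by Smith normal form, a special case of \cite{LV}. A type $\tau$ consists of integers $\tau_1\geq\dots\geq\tau_r\geq0$ for each summand $J$. It is represented by the element $\varphi_\tau$ with components $\mathrm{diag}(t^{\tau_1},\dots,t^{\tau_r})$. The order of vanishing of $\Delta(\varphi_\tau)$ and the codimension of the orbit are
\[
w(\tau)=\sum_J\sum_iw_J\tau_i,\qquad c(\tau)=\sum_J\sum_i\big(1+a(i-1)\big)\tau_i.
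\]
For the second formula, note that the cokernel of $\ad\varphi_\tau\colon\fk_0(\OO)\to\fp_1(\OO)$ has length $\tau_i$ in the $i$-th diagonal entry. It has length $a\min(\tau_i,\tau_j)$ in the Peirce space indexed by $i<j$.

The stabilizer of $\varphi_\tau$ in $K_0(\OO)$ is a pro-unipotent extension of the subgroup $C_\tau\subset C$ that fixes $\varphi_\tau$. Since $C$ is connected, $\varphi_\tau$ is $K_0(F)$-conjugate to $e$. So this stabilizer is conjugate into $C(F)$, and we obtain a homomorphism $\pi_0(C_\tau)\to\pi_0(C(F))=\pi_1(C)$. Each character $\chi$ of the finite group $\pi_1(C)$ thus defines a local system on $BC_\tau$. Put
\[
W_{\zeta,\chi}:=\bigoplus_\tau H^*(BC_\tau;\chi)[-2w(\tau)-2c(\tau)].
\]
This graded vector space is finite-dimensional in each degree and concentrated in even degrees. The type $\tau=0$ contributes $H^*(BC)$.

\begin{prop}\label{prop:Q}
In degrees at most $s(g)$,
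\[
\bigoplus_{w\geq0}H^*(\Q_{\zeta,w})[-2w]\cong\bigoplus_\chi A(W_{\zeta,\chi}).
\]
\end{prop}

\begin{proof}
Let $\boldsymbol\tau=(\tau^1,\dots,\tau^n)$ be a list of nonzero types with $\sum w(\tau^i)=w$. Let $\Q_{\boldsymbol\tau}$ be the stack of objects of $\Q_{\zeta,w}$ together with distinct points $x_1,\dots,x_n$ at which $\varphi$ has these types.

Every twist of $D_0$ by a line bundle has vanishing $\mathbb H^2$. So taking jets of $(E,\varphi)$ at distinct points is a smooth morphism, and $\Q_{\boldsymbol\tau}$ is smooth. The points $x_i$ are recovered from the divisor of $\Delta(\varphi)$. Hence the quotient of $\Q_{\boldsymbol\tau}$ by the permutations of equal types is a locally closed substack of $\Q_{\zeta,w}$, of codimension $\sum(c(\tau^i)-1)$. These finitely many substacks cover $\Q_{\zeta,w}$. Ordering them first by decreasing $n$, and then by increasing $\sum c(\tau^i)$, gives a filtration by open substacks.

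Let $\widehat C_\tau$ be the stabilizer of $\varphi_\tau$ in $K_0(\OO)\rtimes\Aut(\OO)$. Changes of coordinate preserve types, so $\widehat C_\tau$ surjects onto $\Aut(\OO)\simeq\CC^*$. Since all degrees are even,
\[
H^*(B\widehat C_\tau;\chi)\cong H^*(BC_\tau;\chi)\otimes\CC[\psi].
\]

Choosing a formal coordinate at each $x_i$, and an isomorphism of $(E,\varphi)$ with the model $\varphi_{\tau^i}$ there, defines a $\prod_i\widehat C_{\tau^i}$-torsor over $\Q_{\boldsymbol\tau}$. Away from the $x_i$, the pair $(E,\varphi)$ is the same as a $C$-bundle. On each punctured formal disc, the model identifies this bundle with the trivial one. By Beauville--Laszlo gluing \cite{BL}, the total space of the torsor is therefore the stack of $n$-pointed curves with formal coordinates and a $C$-bundle trivialized on the $n$ formal discs. This stack has the homotopy type of $\Sc_{g,n}(BC)$. By Theorem~\ref{thm:scanning}, its cohomology in degrees at most $s(g)$ is $\CC[\pi_1(C)]\otimes A(H^*(BC))$.

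The group $\widehat C_{\tau^i}$ acts by regluing the bundle and changing the coordinate at $x_i$. Regluing by a fixed loop translates the set of components by the class of that loop in $\pi_1(C)$. It changes each fiber integral by an integral over a constant family, and such an integral vanishes in positive degree. So the action on $A(H^*(BC))$ is trivial. In our range the Serre spectral sequence is concentrated in even total degrees, and it gives
\[
H^*(\Q_{\boldsymbol\tau})\cong A(H^*(BC))\otimes\bigoplus_\chi\bigotimes_{i=1}^n\big(H^*(BC_{\tau^i};\chi)\otimes\CC[\psi]\big).
\]
Permutations of the points act by permuting the last $n$ factors.

Every stratum thus has even cohomology in degrees at most $s(g)$, so the Gysin sequences split in this range. Including the shift by $2w$, a point of type $\tau$ raises degrees by $2w(\tau)+2c(\tau)-2$, which is positive. Taking invariants and summing over all unordered lists of types gives
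\[
\bigoplus_\chi A(H^*(BC))\otimes\Sym^\bullet\Big(\bigoplus_{\tau\neq0}H^*(BC_\tau;\chi)\otimes\CC[\psi]\,[2-2w(\tau)-2c(\tau)]\Big).
\]
This is $\bigoplus_\chi A(W_{\zeta,\chi})$.
\end{proof}

\subsection{The stable limit}

\begin{lemma}\label{lem:W}
Suppose that every summand $J$ of $\fp_1$ has even multiplicity $a$. Then, for every $\chi$,
\[
W_{\zeta,\chi}\cong H^*(BC)\otimes\CC[y_{J,i}],\qquad0\leq i<r,\qquad\deg y_{J,i}=2+2w_J+ai.
\]
\end{lemma}

\begin{proof}
At most one summand has $r>1$, and $C$ acts on it through the identity component of its automorphism group. The group $C_\tau$ is the stabilizer of the idempotents obtained by grouping the equal parts of $\tau$.

Up to homotopy, $C/C_\tau$ is a point, the sphere $S^a$, or a flag manifold of the complex, quaternionic or octonionic projective plane. It is simply connected, so $C_\tau$ is connected and $\chi$ plays no role. Put $T=t^a$. The Poincar\'e polynomial of $C/C_\tau$ is the $T$-multinomial coefficient $m_\tau(T)$ of the multiplicities of the parts of $\tau$, zero parts included. Hence the Poincar\'e series of $BC_\tau$ is $m_\tau(T)$ times that of $BC$.

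With $z=t^{2+2w_J}$, each summand $J$ therefore multiplies the Poincar\'e series of $BC$ by
\[
\sum_{\tau_1\geq\dots\geq\tau_r\geq0}z^{\sum\tau_i}\,T^{2\sum(i-1)\tau_i}\,m_\tau(T)=\prod_{i=0}^{r-1}\frac1{1-zT^i}.
\]
For $r\leq3$, this identity follows by summing geometric series in the differences $\tau_i-\tau_{i+1}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For $g\geq5$ we have $\lfloor s(g)\rfloor\leq g-3$. So Theorem~\ref{thm:decomp} and Proposition~\ref{prop:Q} give, in degrees at most $s(g)$,
\begin{equation}\label{eq:general}
H^*\big(\M_B^G(\C_g);\CC\big)\cong\bigoplus_\zeta\ \bigoplus_{\chi\in\Hom(\pi_1(C),\CC^*)}A(W_{\zeta,\chi}).
\end{equation}
The right side does not involve $g$ and is concentrated in even degrees. This proves (1). Each summand is one-dimensional in degree zero, so the number of summands is $N$.

To prove (2), it suffices to show that every $W_{\zeta,\chi}$ is isomorphic to $H^*(BK)=H^*(BG)$. This is clear for $\zeta=0$. In types $A$, $D$, $E$ and $G_2$, every multiplicity $a$ is even. By Lemma~\ref{lem:W}, we must check that the degrees of the basic invariants of $C$, together with the numbers $1+w_J+ai/2$, are the degrees of the basic invariants of $K$. We go through the cases of \S\ref{subsec:delta}.

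In case (i), $C$ is trivial and the $w_J$ are the exponents of $\fk$.

In case (ii) we have $p\equiv q\pmod2$, and $C=\SO_n$ gives $2,4,\dots,n-1$. The lines with $p-j$ odd continue this sequence through the even numbers less than $q$. The lines with $p-j$ even give the positive even numbers less than $p$. If $p$ is even, then $J_1$ gives $p/2$ and $q/2$. Together these are the degrees of $\SO_p\times\SO_q$.

In case (iii), $\fk=\mathfrak{sl}_2\oplus\fk'$, and the line gives the degree $2$ of $\mathfrak{sl}_2$. The remaining degrees are those of $\fk'$, as follows.
\[
\begin{array}{l|l|l|l}
\fg&\text{from }C&\text{from }J&\fk'\\ \hline
E_6&2,3&4,5,6&\mathfrak{sl}_6\\
E_7&2,4,6&6,8,10&\mathfrak{so}_{12}\\
E_8&2,6,8,12&10,14,18&\mathfrak e_7
\end{array}
\]
This completes the proof.
\end{proof}

\end{document}
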